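\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\TV}{\mathrm{Tot.Var.}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tS}{\widetilde S}
\numberwithin{equation}{section}

\begin{document}

\title{A Stable Finite Difference Scheme for\\ Strictly Hyperbolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every strictly hyperbolic system of conservation laws we construct an explicit, conservative difference scheme whose solutions, for data of small total variation, satisfy uniform BV bounds, are uniformly stable in $L^1$, and converge to the vanishing viscosity solution. The scheme has four points and a fixed Courant number, and its flux does not depend on the mesh size. It differs from the upwind Godunov scheme, or from the Lax--Friedrichs scheme, by a term of arbitrarily high order in the jumps. Thus the instability found by Bressan, Jenssen and Baiti is not an unavoidable effect of discretizing both space and time.
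\end{abstract}

\section{Introduction}

Let
\begin{equation}\label{syst}
u_t+f(u)_x=0
\end{equation}
be a strictly hyperbolic system of $m$ conservation laws, with $f$ smooth near the origin of $\R^m$. The theory of solutions with small total variation rests on two estimates: Glimm's BV bound \cite{Gl}, and Lipschitz dependence on the data in $L^1$ \cite{BLY,Bbook}. Bianchini and Bressan \cite{BB} proved both for viscous approximations, with no assumption on the characteristic fields, and obtained in the limit a semigroup $S_t$ of Liu admissible weak solutions. Bianchini extended these results to the semidiscrete upwind scheme \cite{Bi03} and to the Jin--Xin relaxation \cite{Bi06}.

Finite difference schemes have remained outside this theory. Suppose that the eigenvalues of $A(u)=Df(u)$ satisfy
\begin{equation}\label{cfl}
0<\lambda_1(u)<\dots<\lambda_m(u)<1 .
\end{equation}
With $\Delta t=\Delta x$, the Godunov scheme is then
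\begin{equation}\label{god}
u^{n+1}_j=u^n_j-\big[f(u^n_j)-f(u^n_{j-1})\big].
\end{equation}
Serre \cite{Se} observed that the discrete shock profiles of such schemes cannot in general depend continuously on the speed in the BV norm; see also \cite{BBJ}. Bressan, Jenssen and Baiti \cite{BJB} then showed that a shock with nearly rational speed can make the total variation of a solution of \eqref{god} arbitrarily large, and that $L^1$ stability fails as well. They expected every discrete scheme to behave in this way for generic $f$.

The positive results for solutions with general BV data need extra structure. BV bounds hold when the shock curves are straight lines \cite{LT,BJ,YZZ}. Compensated compactness gives convergent subsequences for certain $2\times2$ systems \cite{DiP,DCL}. The a posteriori estimates of \cite{BCS} require that the computed solution be checked to have small variation. We refer to \cite{Bsurv} for a survey.

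In this paper we show that, for every strictly hyperbolic system, both estimates are restored by a small change in the numerical flux. We consider schemes of the form
\begin{equation}\label{scheme}
u^{n+1}_j=u^n_j-\big[F^n_j-F^n_{j-1}\big],\qquad
F_j=f(u_j)+G(u_j,d_j,d_{j+1}),
\end{equation}
where $d_j:=u_j-u_{j-1}$.

\begin{theorem}\label{main}
Assume \eqref{cfl} and let $N\ge2$ be an integer. There exist constants $\delta_0,C,L>0$ and a function $G$, of class $C^{N-1,1}$ near the origin of $\R^{3m}$, with
\begin{equation}\label{Gsmall}
|G(u,d,d')|\le C\,(|d|+|d'|)^N,
\end{equation}
such that the following holds for all initial data satisfying
\begin{equation}\label{data}
\|u^0\|_\infty+\TV\{u^0\}\le\delta_0 .
\end{equation}
\begin{enumerate}
\item[(i)] The solution of \eqref{scheme} is defined for all $n\ge0$, and
\[\TV\{u^n\}\le C\,\TV\{u^0\}.\]
\item[(ii)] Any two such solutions satisfy, for all $n\ge0$,
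\[\sum_j|u^n_j-\tilde u^n_j|\le L\sum_j|u^0_j-\tilde u^0_j|.\]
\item[(iii)] Let $\bar u:\R\to\R^m$ satisfy \eqref{data}, and take as data its cell averages on a grid with $\Delta t=\Delta x=\ve$. As $\ve\to0$, the numerical solutions converge in $L^1_{loc}$ to $S_t\bar u$, uniformly for $t$ in bounded intervals.
\end{enumerate}
\end{theorem}

Neither genuine nonlinearity nor a convex entropy is assumed. The sign condition in \eqref{cfl} is removed by passing to the Lax--Friedrichs form.

\begin{corollary}\label{LF}
Let \eqref{syst} be strictly hyperbolic, and fix any ratio $\mu=\Delta t/\Delta x$ with $\mu\max_i|\lambda_i(0)|<1$. The conclusions of Theorem \ref{main} hold for a scheme
\[
u^{n+1}_j=\frac{u^n_{j-1}+u^n_{j+1}}2-\frac\mu2\big[f(u^n_{j+1})-f(u^n_{j-1})\big]-\big[G^n_{j+1}-G^n_{j-1}\big],
\]
where $G_j=G(u_j,\,u_j-u_{j-2},\,u_{j+2}-u_j)$.
\end{corollary}

The correction $G$ makes the scheme exact on the cell averages of a smooth family of traveling waves. Fluxes designed to treat isolated shocks correctly have been used in computations to reduce downstream oscillations, for example by Zaide and Roe \cite{ZR} and by Aguillon \cite{Ag}. Our estimates follow the strategy of \cite{BB,Bi03}: a decomposition of the gradient into traveling waves, controlled by transversal, area and length functionals. What is new, besides the scheme, is the treatment of the source terms. We never compute them. They vanish on traveling waves, so they are controlled by the distance of the local data from a traveling wave, and on a grid this distance is bounded by quantities that the functionals dissipate.

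Section \ref{mot} explains why cell averages are the natural choice. The traveling waves are constructed in Section \ref{special} and the scheme in Section \ref{constr}. Sections \ref{tv}--\ref{conv} contain the proofs of (i)--(iii). Section \ref{rem} discusses the scope of the result. The estimates for linear transport on a grid are proved in an appendix.

\section{The mass of a discrete shock}\label{mot}

This section serves only as motivation. We recall the argument of Serre \cite{Se}. Let $u^n_j=U(j-\sigma n)$ solve a conservative scheme, where $U$ is continuous and tends rapidly to $u^\pm$ at $\pm\infty$. Consider the mass
\[M(x):=\sum_j\big[U(j+x)-U(j)\big].\]
Clearly $M(x+1)=M(x)+(u^+-u^-)$. Conservation gives $M(x-\sigma)=M(x)-\sigma(u^+-u^-)$. For irrational $\sigma$ these identities force
\begin{equation}\label{serre}
M(x)=x\,(u^+-u^-).
\end{equation}
If the profiles depend continuously on $\sigma$ in BV, then \eqref{serre} must hold at rational speeds too. One component of \eqref{serre} can be achieved there by reparametrizing $U$, but the other $m-1$ generally fail. A shock with nearly rational speed drifts slowly through the phases $x$, and must shed the excess mass in the form of waves of the other families. These are the oscillations of \cite{BJB}.

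Now suppose that $U(x)=\int_{x-1}^x\phi$ for some profile $\phi$. Then
\[M(x)=\int\big[\phi(y+x)-\phi(y)\big]\,dy=x\,(u^+-u^-),\]
whatever the speed. We therefore choose a family of profiles $\phi$ first, and afterwards a scheme that propagates their cell averages.

\section{Special solutions}\label{special}

After a linear change of the unknown, $A(0)$ is diagonal in the standard basis $e_1,\dots,e_m$. We normalize the right and left eigenvectors of $A(u)$ by $e_i\cdot r_i(u)=1$ and $l_i\cdot r_\ell=\delta_{i\ell}$.

Fix a family $i$. Its traveling waves are labelled by points $P=(u,v,\sigma)\in\R^m\times\R\times\R$ close to $P_i:=(0,0,\lambda_i(0))$. We write $O(v^\nu)$ for a smooth function divisible by $v^\nu$.

\subsection{Traveling profiles}

For $\kappa\ne0$, the linear upwind scheme with speed $\lambda$ has the solution $e^{\kappa(j-\sigma n)}$ precisely when
\begin{equation}\label{disp}
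\lambda=\frac{1-e^{-\sigma\kappa}}{1-e^{-\kappa}}=\sigma+\frac{\sigma(1-\sigma)}2\,\kappa+O(\kappa^2).
\end{equation}
For $\lambda=\lambda_i(u)$, this determines $\kappa=\beta\,(\lambda_i(u)-\sigma)$, where $\beta=\beta(u,\sigma)$ is smooth and positive.

Let $b(P)\in\R^m$ be a smooth function with $b(u,0,\sigma)=r_i(u)$, and set
\[c(P):=f(u)-\sigma u-v\,b(P).\]
The linear system
\begin{equation}\label{tang}
\big(A(u)-\sigma-vD_ub\big)\,\tilde r=\tilde\mu\,\partial_v(vb),\qquad e_i\cdot\tilde r=1,
\end{equation}
is nonsingular at $P_i$. It therefore has a smooth solution $(\tilde r,\tilde\mu)(P)$, which equals $(r_i(u),\lambda_i(u)-\sigma)$ when $v=0$. By \eqref{tang}, the function $c$ is constant along the orbits of
\begin{equation}\label{ode}
u'=\beta v\,\tilde r,\qquad v'=\beta v\,\tilde\mu,\qquad\sigma'=0 .
\end{equation}
Let $P(x)$ be the orbit with $P(0)=P$, and let $\phi(x)$ be its $u$-component. Points with $v=0$ are equilibria, and for $x$ in a bounded interval
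\begin{equation}\label{expand}
\phi(x)=u+v\beta\,r_i(u)\int_0^xe^{\kappa s}\,ds+O(v^2).
\end{equation}

\subsection{Cell averages}

Define
\[U(x):=\int_{x-1}^x\phi,\qquad \Phi(x):=c(P)+\int_{x-\sigma}^x\phi .\]
Then
\begin{equation}\label{exact}
U(x-\sigma)=U(x)-\big[\Phi(x)-\Phi(x-1)\big].
\end{equation}
Thus $\Phi$ is the flux that propagates $U$ exactly. Its difference from the Godunov flux is
\[H_i(P):=\Phi(0)-f(U(0)).\]

\begin{lemma}\label{defect}
The function $b$ can be chosen so that $H_i=O(v^N)$ near $P_i$. For $N=2$ one may take $b=r_i(u)$.
\end{lemma}

\begin{proof}
Put $\lambda=\lambda_i(u)$. For $\kappa\ne0$ let
\[I(\theta):=\int_{-\theta}^0\frac{e^{\kappa x}-1}{\kappa}\,dx=\frac{1-e^{-\theta\kappa}}{\kappa^2}-\frac\theta\kappa .\]
By \eqref{expand},
\[H_i=v\,r_i(u)\big[-1+\beta\big(I(\sigma)-\lambda I(1)\big)\big]+O(v^2).\]
By \eqref{disp}, $I(\sigma)-\lambda I(1)=(\lambda-\sigma)/\kappa=1/\beta$. The bracket thus vanishes, also for $\kappa=0$ by continuity. Hence $H_i=O(v^2)$.

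Suppose now that $H_i=v^\nu H^{(\nu)}(u,\sigma)+O(v^{\nu+1})$ with $\nu\ge2$, and replace $b$ by $b+v^{\nu-1}w(u,\sigma)$. Then $c$ changes by $-v^\nu w$. In \eqref{tang} the matrix on the left changes by $O(v^\nu)$, while $\partial_v(vb)$ changes by $\nu v^{\nu-1}w$. The latter change is multiplied by $\tilde\mu=\lambda-\sigma+O(v)$. Consequently the vector field \eqref{ode} changes by a term of the form
\[v^\nu(\lambda-\sigma)\,M\,w(u,\sigma)+O(v^{\nu+1}),\]
where $M=M(u,\sigma)$ is a smooth matrix independent of $w$. By variation of constants about the equilibrium $(u,0,\sigma)$, the change in $\phi(x)$ has the same form, with $M$ depending also on $x$. It follows that $H^{(\nu)}$ is replaced by
\[H^{(\nu)}-\big[\mathrm{Id}+(\lambda-\sigma)M_1(u,\sigma)\big]\,w,\]
with $M_1$ smooth and independent of $w$. The matrix in brackets is invertible near $P_i$, so we can choose $w$ to cancel this term. Finitely many such steps prove the lemma.
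\end{proof}

We shall need some further functions of $P$. Set
\begin{equation}\label{paR}
p:=e_i\cdot\big(\phi(0)-\phi(-1)\big),\quad
a:=\frac{e_i\cdot(\phi(0)-\phi(-\sigma))}{p},\quad
R:=\frac{\phi(0)-\phi(-1)}{p}.
\end{equation}
By \eqref{expand}, $p/v$ is smooth and positive, so $a$ and $R$ are smooth. Using \eqref{disp} we find
\[a=\lambda_i(U(0))+O(v),\qquad R=r_i(U(0))+O(v).\]
The jumps of $U$ are
\begin{equation}\label{jumps}
D(x):=U(x)-U(x-1)=v\beta\,e^{\kappa x}\Big(\frac{1-e^{-\kappa}}\kappa\Big)^2r_i(u)+O(v^2).
\end{equation}
For $\ell=1,\dots,m$ let
\[s_{\ell i}(P):=\big(l_\ell(U(0))\cdot D(0),\ l_\ell(U(0))\cdot D(1)\big)\in\R^2 .\]
If $\ell\ne i$, then $s_{\ell i}=O(v^2)$. Moreover $s_{ii}=\alpha\,(1,\tau)$, where $\alpha/v$ is smooth and positive, and $\tau=e^\kappa+O(v)$. Since $\partial_\sigma\kappa\neq0$ at $P_i$, the map
\begin{equation}\label{coord}
P\mapsto(U(0),\alpha,\tau)
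\end{equation}
is a local diffeomorphism taking $P_i$ to $(0,0,1)$. In particular, three consecutive cell averages determine a nonconstant wave.

\section{Construction of the scheme}\label{constr}

\subsection{The numerical flux}

Let $\cS^\nu$ be the class of functions $g(u,y)$, defined near the origin of $\R^m\times\R^q$ for some $q\ge2$, which are smooth for $y\ne0$ and satisfy $|D_u^kD_y^{k'}g|\le C_{kk'}|y|^{\nu-k'}$ for all $k,k'$. For $\nu\ge1$ such a function is of class $C^{\nu-1,1}$.

Fix a smooth cutoff $\chi(\tau)$, equal to $1$ near $\tau=1$, with small support. For each $i$ fix an even, smooth function $\chi_i(d,d')$ on $\R^{2m}\setminus\{0\}$, homogeneous of degree zero, equal to $1$ near $(e_i,e_i)$ and supported in a narrow double cone around this vector. The $m$ cones are taken disjoint.

Let $g=O(v^\nu)$ be a function on the waves of the $i$-th family, written in the coordinates \eqref{coord}. We extend it to arbitrary small data by
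\[
g^\sharp(u,d,d'):=\chi_i(d,d')\,\chi(\tau)\,g(u,\alpha,\tau),\qquad
\alpha=l_i(u)\cdot d,\quad\tau=\frac{l_i(u)\cdot d'}{l_i(u)\cdot d}.
\]
Then $g^\sharp\in\cS^\nu$. By \eqref{jumps}, the value $g^\sharp(U(0),D(0),D(1))$ equals $g(P)$ on waves of the family $i$ with $P$ close to $P_i$. It vanishes on waves of a family $\ell\ne i$ with $P$ close to $P_\ell$.

The correction in \eqref{scheme} is now defined as
\begin{equation}\label{Gdef}
G:=\sum_{i=1}^mH_i^\sharp .
\end{equation}
By Lemma \ref{defect}, $G\in\cS^N$. This gives \eqref{Gsmall} and the stated regularity.

\subsection{Wave strengths}

The following functions of $(u,d,d')$ are used only in the analysis. With $a$ and $R$ given by \eqref{paR} for the $i$-th family, let
\begin{align*}
a_i&:=\lambda_i(u)+\big[a-\lambda_i(U(0))\big]^\sharp,\qquad
R_i:=r_i(u)+\big[R-r_i(U(0))\big]^\sharp,\\
y_i&:=\big(l_i(u)\cdot d,\ l_i(u)\cdot d'\big)-\sum_{\ell\ne i}s_{i\ell}^\sharp .
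\end{align*}
The functions $a_i$ and $R_i$ are Lipschitz, and reduce to $\lambda_i(u)$ and $r_i(u)$ when $d=d'=0$. The function $y_i$ is $C^{1,1}$, and vanishes on the waves of the other families.

We next modify $y_i$ so that its direction is constant along each wave of its own family. Let $\pi(\sigma)\in\R^2$ be the value of the smooth function $s_{ii}/p$ at $(0,0,\sigma)$. In the coordinates \eqref{coord},
\[p\,\pi(\sigma)-s_{ii}=\alpha\,g_i(U(0),\alpha,\tau),\qquad g_i(0,0,\tau)=0,\]
with $g_i$ smooth. For $y=\alpha(1,\tau)\in\R^2$ put
\[
\mathcal Y_i(u,y):=y+\alpha\chi(\tau)g_i(u,\alpha,\tau),\qquad
\Theta_{i,u}(y):=y+\alpha\chi(\tau)g_i(u,0,\tau).
\]
Both are set equal to $y$ when the first component of $y$ is zero. Then $\mathcal Y_i-\Theta_i\in\cS^2$. The map $\Theta_{i,u}$ is homogeneous of degree one, and $\Theta_{i,u}-\mathrm{Id}$ is $O(|u|)$ in $C^2$ on the unit circle. We define the \emph{strength} of the $i$-th wave as the vector
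\[Y_i(u,d,d'):=\mathcal Y_i\big(u,y_i(u,d,d')\big)\in\R^2 .\]
Where $u,d,d'$ are $O(\delta)$, these definitions give
\begin{equation}\label{almost}
Y_i=(e_i\cdot d,\ e_i\cdot d')+Z_i(u,d,d'),\qquad Z_i(u,0,0)=0,\qquad\mathrm{Lip}(Z_i)\le C\delta .
\end{equation}

Fix compact neighborhoods of the points $P_i$, so small that the properties of the extensions $g^\sharp$ stated above hold at $P(x)$ for all $|x|\le6$. By an \emph{$i$-wave} we mean the function $U$ determined by a point $P$ in the $i$-th neighborhood. Evaluate all functions at $(U(x),D(x),D(x+1))$, and write $p(x)=p(P(x))$. On an $i$-wave we then have $f(U)+G=\Phi$, so that by \eqref{exact} one step of the scheme translates $U$ by $\sigma$. Moreover,
\begin{gather}
Y_i(x)=p(x)\,\pi(\sigma),\qquad y_\ell(x)=Y_\ell(x)=0\ \ (\ell\ne i),\qquad U'(x)=p(x)R_i(x),\label{w1}\\
p(x-\sigma)=(1-a_i(x))\,p(x)+a_i(x-1)\,p(x-1).\label{w2}
\end{gather}
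The last identity follows at once from \eqref{paR}.

The ratio of the components of $\pi(\sigma)$ is $e^{\kappa(0,\sigma)}$. As in \eqref{coord}, we can therefore use $U(0)$, the first component of $p\pi$ and this ratio as coordinates for $P$. Hence there is a cone
\[\Gamma:=\big\{Y=(Y',Y''):\ |Y''-Y'|\le\gamma|Y'|\big\},\qquad 0<\gamma<\tfrac12,\]
with the following property. For every $i$, every small $u$ and every small $Y\in\Gamma$, some $i$-wave has $U(0)=u$ and $Y_i(0)=Y$. We take $\gamma$ so small that the translates of this wave by at most two cells are again $i$-waves.

\subsection{Distance from a traveling wave}

From now on all sequences $(u_j)$ satisfy
\begin{equation}\label{apriori}
\|u\|_\infty+\TV\{u\}\le\delta,
\end{equation}
with $\delta$ small. The constants $C,c_0>0$ depend only on $f$ and on the choices made above. We write $X\simeq X'$ if $c_0X\le X'\le CX$. We abbreviate $Y_{i,j}=Y_i(u_j,d_j,d_{j+1})$, and likewise for $y_i,a_i,R_i$.

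Let $I_j=\{j-2,\dots,j+2\}$ and $\bu_j=(u_{j-3},\dots,u_{j+3})$. Let $\mathcal W\subset\R^{7m}$ be the compact set of all $\bU=(U(-3),\dots,U(3))$, where $U$ is a wave of any family. Define
\[\rho_j:=\max_{j-2\le k\le j+3}|d_k|,\qquad\eta_j:=\mathrm{dist}(\bu_j,\mathcal W).\]
Since $\mathcal W$ contains the small constants, $\eta_j\le C\rho_j$. By \eqref{almost},
\begin{equation}\label{rho}
\rho_j\simeq\sum_i\sum_{k\in I_j}|Y_{i,k}| .
\end{equation}

Given a real sequence $g$, regarded as a density of waves of the family $i$, we measure its interaction with $u$ near $j$ by
\begin{equation}\label{Idef}
\cI_{i,j}(g):=\sum_{k,k'\in I_j}\Big\{\sum_{\ell\ne i}|g_k||Y_{\ell,k'}|+|g_kY_{i,k'}-g_{k'}Y_{i,k}|\Big\}
+\sum_{\substack{k\in I_j\\ Y_{i,k}\notin\Gamma}}|g_k||Y_{i,k}| .
\end{equation}

\begin{lemma}\label{dist}
For every $i$ and every real sequence $g$,
\[\eta_j\max_{k\in I_j}|g_k|\le C\,\cI_{i,j}(g).\]
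\end{lemma}

\begin{proof}
Take $j=0$ and normalize $\max_{I_0}|g_k|=|g_{k_1}|=1$. Put $\cI=\cI_{i,0}(g)$. Since $\eta_0\le C\rho_0$, we may assume that $\cI<\theta\rho_0$ for a small constant $\theta$.

For $\ell\ne i$ and $k\in I_0$ we have $|Y_{\ell,k}|\le\cI$. By \eqref{rho}, the maximum $M$ of $|Y_{i,k}|$ over $I_0$ is then at least $c_0\rho_0$. Let it be attained at $k_0$. The term with indices $k_0,k_1$ in \eqref{Idef} gives $M\le\cI+|g_{k_0}|M$, so $|g_{k_0}|\ge1/2$. It follows that $Y_{i,k_0}\in\Gamma$, since otherwise $\cI\ge M/2$. It also follows that every $Y_{i,k}$, $k\in I_0$, lies within $2\cI$ of the line $\Lambda:=\R\,Y_{i,k_0}$.

Let $U$ be the $i$-wave with $U(k_0)=u_{k_0}$ and $Y_i(k_0)=Y_{i,k_0}$. By \eqref{almost},
\begin{equation}\label{close}
|u_k-U(k)|\le C\,\cI
\end{equation}
for $|k-k_0|\le1$. We extend \eqref{close} one cell at a time. Suppose it holds at $k-1$ and $k$, where $k\in I_0$, and put $w=d_{k+1}-D(k+1)$. By \eqref{almost},
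\[Y_{\ell,k}-Y_\ell(k)=(0,\,e_\ell\cdot w)+O(\cI+\delta|w|),\qquad\ell=1,\dots,m .\]
By \eqref{w1}, the left side is $O(\cI)$ for $\ell\ne i$, and lies within $2\cI$ of $\Lambda$ for $\ell=i$. The line $\Lambda\subset\Gamma$ is uniformly transversal to both coordinate axes. Hence $|w|\le C(\cI+\delta|w|)$, which proves \eqref{close} at $k+1$. The step to the left is the same, with the two components interchanged. After at most four steps we obtain $\eta_0\le C\cI$.
\end{proof}

\section{Estimates on the total variation}\label{tv}

For two vectors, or two numbers, we denote the loss of length in their sum by
\[\cL(X,X'):=|X|+|X'|-|X+X'| .\]
Multiplying by $|X|+|X'|+|X+X'|$, one finds that for $X,X'\neq0$
\begin{equation}\label{gap}
\cL(X,X')\simeq\min\{|X|,|X'|\}\,\Big|\frac X{|X|}-\frac{X'}{|X'|}\Big|^2 .
\end{equation}
A superscript $+$ indicates a value after one step of \eqref{scheme}.

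\subsection{The source terms}

Define $Q_{i,j}$ by
\begin{equation}\label{Yeq}
Y_{i,j}^+=(1-a_{i,j})\,Y_{i,j}+a_{i,j-1}\,Y_{i,j-1}+Q_{i,j}.
\end{equation}
It is a function of $\bu_j$ alone. By \eqref{w1} and \eqref{w2}, it vanishes on $\mathcal W$.

\begin{lemma}\label{source}
We have $|Q_{i,j}|\le C\delta\,\cL(Y_{i,j},Y_{i,j-1})+C\rho_j\eta_j$.
\end{lemma}

\begin{proof}
Take $j=0$ and drop the index $i$. Write $\bu,\rho,\eta$ for $\bu_0,\rho_0,\eta_0$. Put $\lambda=\lambda_i(u_0)$ and $\Theta=\Theta_{i,u_0}$. The map $\Theta$ is invertible, because $\Theta-\mathrm{Id}$ has Lipschitz constant $O(\delta)$. With
\[X=(1-\lambda)\,\Theta^{-1}(Y_0),\qquad X'=\lambda\,\Theta^{-1}(Y_{-1}),\]
we split $Q=J+E$, where
\begin{align*}
J&=\Theta(X+X')-\Theta(X)-\Theta(X'),\\
E&=Y_0^+-\Theta(X+X')+(a_0-\lambda)Y_0-(a_{-1}-\lambda)Y_{-1}.
\end{align*}

Let $\vartheta$ be a component of $\Theta-\mathrm{Id}$. It is homogeneous and $O(\delta)$ in $C^2$ on the circle. Thus the functions $C\delta|y|\pm\vartheta(y)$ are convex, and hence subadditive. This gives $|J|\le C\delta\cL(X,X')$. Since $\Theta$ changes lengths and angles by bounded factors, \eqref{gap} yields $|J|\le C\delta\cL(Y_0,Y_{-1})$.

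It remains to prove that $|E|\le C\rho\eta$. Consider
\[\xi:=y_0^+-(1-\lambda)y_0-\lambda y_{-1}.\]
This is a $C^{1,1}$ function of $\bu$. It vanishes together with its gradient when $\bu$ is constant, because there the linearization of \eqref{scheme} is the linear upwind scheme. Therefore
\begin{equation}\label{xi}
|\xi|\le C\rho^2,\qquad|\nabla\xi|\le C\rho .
\end{equation}
For $k=0,-1$ we have $Y_k=\Theta(y_k)+O(\rho|y_k|)$ and $a_k-\lambda=O(\rho)$. Likewise $Y_0^+=\Theta(y_0^+)+O(\rho|y_0^+|)$. Since $\Theta^{\pm1}$ are Lipschitz, it follows that
\begin{equation}\label{Ecrude}
|E|\le C|\xi|+C\rho\,(|y_0|+|y_{-1}|).
\end{equation}
Let $\bU\in\mathcal W$ be a point nearest to $\bu$, and let $\theta>0$ be a small constant. There are three cases.

\smallskip\noindent
\emph{Case 1: $\eta\ge\theta\rho$.} Then \eqref{xi} and \eqref{Ecrude} give $|E|\le C\rho^2\le C\rho\eta$.

\smallskip\noindent
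\emph{Case 2: $\eta<\theta\rho$, and $\bU$ is an $\ell$-wave with $\ell\ne i$.} By \eqref{w1}, the functions $\xi,y_0,y_{-1}$ vanish at $\bU$. Hence $|\xi|\le C\rho\eta$ and $|y_0|+|y_{-1}|\le C\eta$ at $\bu$, and \eqref{Ecrude} applies again.

\smallskip\noindent
\emph{Case 3: $\eta<\theta\rho$, and $\bU$ is an $i$-wave.} We keep the number $\rho$ fixed and regard all other quantities as functions on the ball of radius $\theta\rho$ about $\bU$. By \eqref{jumps}, on this ball the components of $y_0,y_{-1},y_0^+$ all have the same sign, and have size $\simeq\rho$.

Call a function \emph{negligible} if it is $O(\rho^2)$ on the ball, with Lipschitz constant $O(\rho)$. The product of two Lipschitz functions of size $O(\rho)$ is negligible. So are $\xi$, $(a_k-\lambda)Y_k$, and
\[Y_k-\Theta(y_k)=\big[\mathcal Y_i(u_k,y_k)-\Theta_{i,u_k}(y_k)\big]+\big[\Theta_{i,u_k}(y_k)-\Theta_{i,u_0}(y_k)\big].\]
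The same holds for $Y_0^+-\Theta(y_0^+)$.

Let $W,W'$ be Lipschitz functions of size $\simeq\rho$ whose difference is negligible. Then
\[\Theta^{\pm1}(W)-\Theta^{\pm1}(W')=\int_0^1D\Theta^{\pm1}\big(W'+t(W-W')\big)\,dt\ (W-W')\]
is negligible too, because the integral is bounded and has Lipschitz constant $O(1/\rho)$. Applying this first to $\Theta^{-1}$, we see that $X+X'-y_0^+$ is negligible. Applying it to $\Theta$, we conclude that $E$ is negligible.

At $\bU$ we have $Q=0$. Also $J=0$ there, because $Y_0$ and $Y_{-1}$ point in the same direction. Thus $E(\bU)=0$, and $|E(\bu)|\le C\rho\eta$.
\end{proof}

\subsection{Interaction estimates}

Let $u^n$ be a solution of \eqref{scheme} that satisfies \eqref{apriori} for $0\le n\le T$. For a scalar or vector valued $g=(g^n_j)$ set
\[
\|g\|_i:=\sum_j|g^0_j|+\sum_{n<T}\sum_j\big|g^{n+1}_j-(1-a^n_{i,j})\,g^n_j-a^n_{i,j-1}\,g^n_{j-1}\big| .
\]
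The next lemma contains the discrete length, transversal and area estimates. It uses only that $a^n_{i,j}=\lambda_i(0)+O(\delta)$, and is proved in the appendix.

\begin{lemma}\label{linear}
For scalar or vector valued $g$,
\begin{equation}\label{len}
\max_{n\le T}\sum_j|g^n_j|+\sum_{n<T}\sum_j\cL(g^n_j,g^n_{j-1})\le C\|g\|_i .
\end{equation}
For scalar $g,\tilde g$ and $\ell\ne i$,
\begin{align}
\sum_{n<T}\sum_{|j-k|\le4}|g^n_j||\tilde g^n_k|&\le C\|g\|_i\|\tilde g\|_\ell,\label{trans}\\
\sum_{n<T}\sum_{|j-k|\le4}|g^n_j\tilde g^n_k-g^n_k\tilde g^n_j|&\le C\|g\|_i\|\tilde g\|_i.\label{area}
\end{align}
\end{lemma}

The last sum in \eqref{Idef} corresponds to the terms treated by energy estimates in \cite{BB}. Here it can be bounded at each fixed time. The reason is that outside $\Gamma$ the jumps either alternate in sign or vary geometrically, and geometric growth cannot continue indefinitely.

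\begin{lemma}\label{static}
Let $g\in\ell^1$ be real, and set
\[
\omega_j=|g_jY_{i,j+1}-g_{j+1}Y_{i,j}|,\qquad
\epsilon_j=\omega_{j-1}+\omega_j+|g_j|\sum_{\ell\ne i}\sum_{|k-j|\le1}|Y_{\ell,k}| .
\]
Then
\[\sum_{j:\ Y_{i,j}\notin\Gamma}|g_j||Y_{i,j}|\le C\sum_j\epsilon_j+C\delta\sum_j\cL(g_j,g_{j+1}).\]
\end{lemma}

\begin{proof}
Write $Y_{i,j}=Y_j=(Y_j',Y_j'')$. By \eqref{almost}, consecutive strengths nearly share a component:
\[|Y_j''-Y_{j+1}'|\le C\delta\sum_\ell\big(|Y_{\ell,j}|+|Y_{\ell,j+1}|\big).\]
Multiply this inequality, and the one for $j-1$, by $|g_j|$. Then replace $g_jY_{j\pm1}$ by $g_{j\pm1}Y_j$, at the cost of $\omega_j$ or $\omega_{j-1}$. This yields
\begin{equation}\label{ratio}
\begin{aligned}
|g_jY_j''-g_{j+1}Y_j'|&\le C\epsilon_j+C\delta\,(|g_j|+|g_{j+1}|)\,|Y_j|,\\
|g_{j-1}Y_j''-g_jY_j'|&\le C\epsilon_j+C\delta\,(|g_j|+|g_{j-1}|)\,|Y_j| .
\end{aligned}
\end{equation}
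Introduce the function
\[\psi(Y):=\big(|Y''|-(1+\tfrac\gamma2)|Y'|\big)_+-\big(|Y'|-(1+\tfrac\gamma2)|Y''|\big)_+ .\]
If $\psi(Y_j)>0$, then \eqref{ratio} gives, for small $\delta$,
\[|g_j||Y_j|\le|g_{j+1}||Y_j|+C\epsilon_j,\qquad|g_{j-1}||Y_j|\le(1-c_0)|g_j||Y_j|+C\epsilon_j .\]
If $\psi(Y_j)<0$, the same holds with $j+1$ and $j-1$ interchanged. Since $|\psi(Y)|\le|Y|$, in all cases
\begin{equation}\label{psi}
\psi(Y_j)\big(|g_{j+1}|-|g_{j-1}|\big)\ge c_0|g_j||\psi(Y_j)|-C\epsilon_j .
\end{equation}
On the other hand, $\psi$ is Lipschitz and $\psi(tY)=|t|\psi(Y)$. Therefore
\[\sum_j\psi(Y_j)\big(|g_{j+1}|-|g_{j-1}|\big)=\sum_j\big[\psi(g_{j+1}Y_j)-\psi(g_jY_{j+1})\big]\le C\sum_j\omega_j .\]
Together with \eqref{psi}, this gives $\sum_j|g_j||\psi(Y_j)|\le C\sum_j\epsilon_j$. We have thus bounded the contribution of all $j$ for which one of $|Y_j'|,|Y_j''|$ is at least $1+\gamma$ times the other, since there $|\psi(Y_j)|\ge c_0|Y_j|$.

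For the remaining $j$ with $Y_j\notin\Gamma$, the components of $Y_j$ have opposite signs and comparable sizes. If $g_jg_{j+1}\ge0$, the first line of \eqref{ratio} gives $|g_j||Y_j|\le C\epsilon_j$. If $g_jg_{j+1}<0$, it gives
\[|g_j||Y_j|\le C\epsilon_j+C|Y_j|\min\{|g_j|,|g_{j+1}|\}\le C\epsilon_j+C\delta\,\cL(g_j,g_{j+1}).\qedhere\]
\end{proof}

Set $V(T):=\sum_i\|Y_i\|_i$. We apply Lemma \ref{linear}, with $\tilde g$ a component of one of the strengths, and then Lemma \ref{static}. For every scalar $g$ this gives
\begin{equation}\label{inter}
\sum_{n<T}\sum_j\cI^n_{i,j}(g^n)\le C\big(\delta+V(T)\big)\|g\|_i .
\end{equation}

\subsection{Proof of the BV bound}

Let $V_0=\TV\{u^0\}$. By \eqref{almost}, $V(0)\le C_0V_0$ for a fixed $C_0$. By \eqref{rho} and Lemma \ref{dist},
\[\rho_j\eta_j\le C\sum_i\big[\cI_{i,j}(Y_i')+\cI_{i,j}(Y_i'')\big].\]
We sum the estimate of Lemma \ref{source} over $i$, $j$ and $n<T$. Using \eqref{len} and \eqref{inter}, we obtain
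\begin{equation}\label{boot}
V(T)\le C_0V_0+C\big(\delta+V(T)\big)V(T).
\end{equation}

We now show by induction on $T$ that $V(T)\le2C_0V_0$ and that \eqref{apriori} holds up to time $T$, with $\delta=C_1\delta_0$ for a suitable constant $C_1$. Assume this for some $T$. By \eqref{len} and \eqref{almost},
\begin{equation}\label{TVn}
\TV\{u^n\}\le CV_0\qquad(n\le T).
\end{equation}
One step of the scheme preserves the limit at $-\infty$ and multiplies the variation by at most a constant. If $C_1$ is large enough, \eqref{apriori} therefore holds at time $T+1$. The choice of $C_1$ is independent of $T$ and of the small number $\delta_0$.

Lemma \ref{source} gives $|Q_{i,j}|\le C\delta\rho_j$, and so $V(T+1)\le V(T)+C\delta V_0\le3C_0V_0$. For small $\delta_0$, the inequality \eqref{boot} at time $T+1$ improves this to $V(T+1)\le2C_0V_0$. This completes the induction, and \eqref{TVn} proves Theorem \ref{main}(i).

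\section{Stability estimates}\label{stab}

Let $u^n$ be a solution with data satisfying \eqref{data}. Let $z^n$ solve the linearization of \eqref{scheme} about $u^n$, with $z^0\in\ell^1$. The vectors $R_{i,j}=e_i+O(\delta)$ form a basis, so we can define $h_{i,j}$ and $q_{i,j}$ by
\[z_j=\sum_ih_{i,j}R_{i,j},\qquad h^+_{i,j}=(1-a_{i,j})\,h_{i,j}+a_{i,j-1}\,h_{i,j-1}+q_{i,j}.\]

\begin{lemma}\label{source2}
We have $|q_{i,j}|\le C\sum_\ell\cI_{\ell,j}(h_\ell)$.
\end{lemma}

\begin{proof}
Take $j=0$, and let $\bz=(z_k)_{k\in I_0}$. We can write $q_{i,0}=B(\bu_0)\bz$, where $B(\bu)$ is a linear form. It is Lipschitz in $\bu$, because $DG$, $a_i$ and the $R_\ell$ are Lipschitz. It vanishes when $\bu$ is constant. By Lemma \ref{dist},
\[\eta_0|\bz|\le C\sum_\ell\cI_{\ell,0}(h_\ell),\]
so errors of order $\eta_0|\bz|$ may be discarded. It thus suffices to estimate $B(\bU)\bz$, where $\bU\in\mathcal W$ is nearest to $\bu_0$.

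If $\bU$ is constant, then $B(\bU)=0$. Otherwise it is an $\ell$-wave with $p(0)\ne0$, and $|B(\bU)|\le C|p(0)|$. Differentiating \eqref{exact} in $x$ shows that $\zeta=(U'(k))_{k\in I_0}$ is translated by $\sigma$ under the linearized scheme. By \eqref{w1} and \eqref{w2}, this implies $B(\bU)\zeta=0$.

We subtract from $\bz$ the multiple $h_{\ell,0}\,\zeta/p(0)$. Since $R_{\ell,k}-R_\ell(k)=O(\eta_0)$, we get
\[
|B(\bU)\bz|\le C\sum_{k\in I_0}\Big\{|p(0)|\sum_{i'\ne\ell}|h_{i',k}|+\big|p(0)h_{\ell,k}-p(k)h_{\ell,0}\big|\Big\}+C\eta_0|\bz| .
\]
Finally, $p(k)\pi(\sigma)=Y_{\ell,k}+O(\eta_0)$ and $|\pi(\sigma)|\simeq1$. Up to $O(\eta_0|\bz|)$, the terms in braces are therefore bounded by terms that appear in $\cI_{i',0}(h_{i'})$ and $\cI_{\ell,0}(h_\ell)$.
\end{proof}

For each $T$ the norms $\|h_i\|_i$ are finite. Lemma \ref{source2}, \eqref{inter} and the bound on $V(T)$ give
\[\sum_i\|h_i\|_i\le C\sum_j|z^0_j|+C\delta_0\sum_i\|h_i\|_i .\]
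For small $\delta_0$ the last term is absorbed. By \eqref{len},
\begin{equation}\label{zbound}
\sum_j|z^n_j|\le L\sum_j|z^0_j|\qquad(n\ge0).
\end{equation}

The set of data \eqref{data} is convex. We join $u^0$ to $\tilde u^0$ by a segment, and apply \eqref{zbound} to the derivative of the solution along it. The value $z^n_j$ depends only on $z^0_k$ with $j-2n\le k\le j+n$, so we may first truncate $z^0$. Integration along the segment gives
\begin{equation}\label{local}
\sum_{j_1\le j\le j_2}|u^n_j-\tilde u^n_j|\le L\sum_{j_1-2n\le j\le j_2+n}|u^0_j-\tilde u^0_j|
\end{equation}
for all $j_1\le j_2$. This proves Theorem \ref{main}(ii).

\section{Convergence}\label{conv}

We use the following facts from \cite[Theorem 1 and \S\S12--13]{BB}. For data $\bar u$ with small supremum and variation, $t\mapsto S_t\bar u$ is a weak solution of \eqref{syst}, Lipschitz in $L^1$, with $\TV\{S_t\bar u\}\le C\,\TV\{\bar u\}$. The semigroup $S$ has finite propagation speed $\hat\lambda$, and we may take $\hat\lambda>2$. At every point of approximate jump the solution satisfies Liu's condition. That is, the shock speed does not exceed the speed of the shock from $u^-$ to any intermediate state on the Hugoniot curve.

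Below, the data are taken so small that every function to which we apply an evolution operator satisfies \eqref{data}. The constant $\delta_0$ in the theorem is reduced accordingly.

\subsection{The limit semigroup}

Let $S^\ve_t\bar u$ be the piecewise constant numerical solution, and let $\ve_\nu\to0$. By (i),
\[\|S^\ve_t\bar u-S^\ve_s\bar u\|_{L^1}\le C(|t-s|+\ve).\]
Apply Helly's theorem to a countable set of data that is dense in $L^1_{loc}$, and then use \eqref{local}. We obtain a subsequence along which $S^\ve_t\bar u\to\tS_t\bar u$ in $L^1_{loc}$ for all data, locally uniformly in $t$. It suffices to show that $\tS=S$.

The limit $\tS$ is a Lipschitz semigroup. It inherits the BV bound and the local estimate \eqref{local}. Its trajectories are weak solutions, by the Lax--Wendroff theorem \cite{LW}. For any Lipschitz curve $w(t)$ of small data we have the standard error formula \cite[Theorem 2.9]{Bbook}
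\begin{equation}\label{err}
\|\tS_Tw(0)-w(T)\|_{L^1}\le L\int_0^T\liminf_{s\to0+}\frac{\|\tS_sw(t)-w(t+s)\|_{L^1}}s\,dt .
\end{equation}

We also need an elementary comparison. Let $w,\tilde w$ be weak solutions, continuous in $L^1$, with the same initial data and with variation at most $\theta$ at all times. Then
\begin{equation}\label{frozen}
\|w(t)-\tilde w(t)\|_{L^1}\le C\theta^2t .
\end{equation}
Indeed, let $u^*$ be their common limit at $-\infty$. Both solve the linear system $w_t+A(u^*)w_x=0$ up to a source $\partial_x[A(u^*)w-f(w)]$, whose mass at each time is $O(\theta^2)$.

\begin{lemma}\label{shock}
Every small Liu admissible shock $(u^-,u^+,\sigma)$ is a trajectory of $\tS$.
\end{lemma}

\begin{proof}
Let $i$ be the family of the shock. For $\sigma'$ near $\lambda_i(0)$, consider the equation
\[c(u,v,\sigma')=f(u^-)-\sigma'u^- .\]
By the implicit function theorem, its small solutions form a curve $(u,v)(s,\sigma')$ parametrized by $s=e_i\cdot(u-u^-)$. We have $v(0,\sigma')=0$ and $\partial_sv(0,\sigma')=\lambda_i(u^-)-\sigma'$. Thus $v/s$ is smooth and strictly decreasing in $\sigma'$. Its zero $\sigma'=\sigma(s)$ is the shock speed along the Hugoniot curve of $u^-$.

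Let $s^+=e_i\cdot(u^+-u^-)$. Liu's condition states that $\sigma(s)\ge\sigma$ for $s$ between $0$ and $s^+$. On this interval we therefore have $v(s,\sigma)/s\ge0$, and $v(\cdot,\sigma)$ vanishes at both ends.

The curve with $\sigma'=\sigma$ is invariant under \eqref{ode}, and $s'=\beta v$ along it. Each component of $\{v\ne0\}$ between $0$ and $s^+$ is thus a heteroclinic orbit, running in the direction from $u^-$ to $u^+$. Its cell averages give an exact solution $u^n_j=U(j-\sigma n)$ of \eqref{scheme}. Letting $\ve\to0$ and using \eqref{local}, we see that $\tS$ moves the jump between its end states with speed $\sigma$.

Given $\theta>0$, choose a monotone sequence $0=s_0,\dots,s_K=s^+$ of zeros of $v(\cdot,\sigma)$ such that two consecutive points either bound such a component or are at distance at most $\theta$. The states $u(s_k,\sigma)$ are all related by the Rankine--Hugoniot equations with speed $\sigma$. Let $w(t)$ take these values in order, with jumps on $K$ distinct parallel lines of speed $\sigma$.

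For short times, $\tS$ acts on each jump separately. Jumps of the first kind contribute nothing to \eqref{err}. By \eqref{frozen}, a jump of the second kind contributes $O(|s_k-s_{k-1}|^2)$ to the integrand. Hence $\|\tS_Tw(0)-w(T)\|_{L^1}\le C\theta T$. Now let the lines merge, and then let $\theta\to0$.
\end{proof}

\subsection{Identification of the limit}

We apply \eqref{err} to $w(t)=S_t\bar u$, following the usual uniqueness argument \cite{Bbook,BDL}. By the structure theorem for BV functions, almost every $t$ has the following property; see \cite[Theorem 2.6]{Bbook} and \cite[\S2]{BDL}. Each jump point $\bar x$ of $w(t)$ is a point of approximate jump of $w$, with states $w(t,\bar x\pm)$. Moreover, on the interval $|x-\bar x|\le\hat\lambda s$, the function $w(t+s)$ differs from the corresponding single shock by $o(s)$ in $L^1$.

Fix such a $t$ and $\theta>0$. Choose finitely many points so that the variation $\theta_k$ of $w(t)$ on each complementary open interval is at most $\theta$. On such an interval, replace $w(t)$ by its constant extension to the whole line. Finite propagation speed, the BV bounds and \eqref{frozen} show that $\tS_sw(t)$ and $w(t+s)$ differ in $L^1$ by at most $C\theta_k^2s$ on the interval shortened by $\hat\lambda s$ at both ends.

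On the remaining intervals $|x-\bar x|\le\hat\lambda s$, the difference is $o(s)$. If $w(t)$ jumps at $\bar x$, this follows from Lemma \ref{shock} and \eqref{local}. If $w(t)$ is continuous at $\bar x$, it follows from the preceding argument, applied to arbitrarily small neighborhoods of $\bar x$.

The integrand in \eqref{err} is thus at most $C\sum_k\theta_k^2\le C\theta$. Since $\theta$ is arbitrary, $\tS_T\bar u=S_T\bar u$. This completes the proof of Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{LF}]
The flux $\tilde f(u)=\frac12(u+\mu f(u))$ satisfies \eqref{cfl} near the origin. Let $G$ be its correction. Each of the sequences $w^n_k=u^n_{2k-n+r}$, $r\in\mathbb Z$, then solves \eqref{scheme} with flux $\tilde f$. This gives global existence and (ii). Comparing a solution with its translate by one cell gives (i).

The data of each sequence differ by $O(\Delta x)$ in $L^1$ from the averages of $\bar u$ on cells of length $2\Delta x$. By (ii) and (iii) for $\tilde f$, all the sequences converge to the vanishing viscosity solution with flux $\tilde f$, in the coordinates $\tilde t=t/\mu$, $\tilde x=\frac12(x+t/\mu)$. This change of coordinates transforms \eqref{syst} into the system with flux $\tilde f$, and only multiplies the viscosity by a constant. Hence the limit is $S_t\bar u$.
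\end{proof}

\section{Concluding remarks}\label{rem}

\noindent{\bf 1.} On smooth solutions, $G_j-G_{j-1}=O(\Delta x^{N+1})$. The schemes \eqref{god} and \eqref{scheme} thus have the same linearization at constant states and the same modified equation up to any prescribed order. For the systems of \cite{BJB}, one is BV stable and the other is not. No criterion based on finitely many terms of the modified equation can decide BV stability.

\medskip\noindent{\bf 2.} The proof of Lemma \ref{shock} shows that \eqref{scheme} has a discrete profile for every small shock satisfying Liu's condition strictly. All these profiles come from the smooth equations \eqref{ode}. The distinction between rational and Diophantine speeds made in \cite{MR,LY} does not arise.

\medskip\noindent{\bf 3.} Our estimates also say something about the Godunov scheme itself. For a solution of \eqref{god}, the source in \eqref{Yeq} has an additional term $O(\rho_j^N)$. This adds $CTV_0^N$ to the right side of \eqref{boot}, and the induction still closes for $T\le V_0^{2-N}$. Since $N$ is arbitrary, the number of steps needed for the instability of \cite{BJB} to develop from small data exceeds every power of $1/V_0$.

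\medskip\noindent{\bf 4.} We have not addressed the convergence of the uncorrected scheme \eqref{god}, and we obtain no rate of convergence for \eqref{scheme}. The correction depends on $f$, and $\delta_0$ depends on $N$. Evaluating $G$ requires integrating \eqref{ode} over three cells and inverting \eqref{coord}. The construction shows that a stable scheme exists; we make no claim about its efficiency.

\section{Appendix}

We prove Lemma \ref{linear}. The functionals are discrete versions of those in \cite[\S\S7--8]{BB}. Split each time step into a transport step
\[\hat g_j=(1-a_j)g_j+a_{j-1}g_{j-1}\]
and the addition of the source. In the transport step, mass at $j$ moves to $j+X_j$, where $X_j\in\{0,1\}$ is a random variable with mean $a_j$. All such variables below are independent.

\paragraph{Length.} We have
\[\sum_j|\hat g_j|=\sum_j|g_j|-\sum_j\cL\big((1-a_j)g_j,\,a_{j-1}g_{j-1}\big).\]
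The coefficients $a_j$ stay away from $0$ and $1$. Summing in time and using \eqref{gap}, we get \eqref{len}.

Each of the two potentials below is nonnegative and bounded by $C\|g\|_{\ell^1}\|\tilde g\|_{\ell^1}$. Each is also a seminorm in either argument. By \eqref{len}, its initial value and its total increase due to the sources are therefore bounded by the right side of the inequality to be proved. It remains to check that it decreases sufficiently in a transport step.

\paragraph{Transversal interactions.} Assume $i<\ell$, and consider
\[\sum_{j,k}K(k-j)\,|g_j||\tilde g_k|,\qquad K(x)=\frac1{1+e^{\theta x}} .\]
After a transport step, this is at most the same sum with $K(k-j)$ replaced by $\mathbb E\,K(k-j+X)$. Here $|X|\le1$ and $\mathbb EX=a_{\ell,k}-a_{i,j}\ge c_0$. Since $K'<0$ and $|K''|\le\theta|K'|$, Taylor's formula gives
\[\mathbb E\,K(x+X)-K(x)\le-(c_0-C\theta)\,|K'(x)| .\]
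Fixing $\theta>0$ small, we obtain \eqref{trans}.

\paragraph{Area.} Put $\omega_{jk}=g_j\tilde g_k-g_k\tilde g_j$, and consider
\[\sum_{j<k}K(k-j)\,|\omega_{jk}|,\qquad K(x)=1-e^{-x}.\]
Let $\Pi_{jj'}$ be the probability of moving from $j$ to $j'$. Two particles cannot exchange their order in one step, so $\Pi_{kj'}\Pi_{jk'}=0$ whenever $j<k$ and $j'<k'$. Hence, as in \cite{KM},
\[\hat\omega_{j'k'}=\sum_{j<k}\Pi_{jj'}\Pi_{kk'}\,\omega_{jk}\qquad(j'<k').\]
Since $K(0)=0$, the potential after the transport step is at most
\[\sum_{j<k}|\omega_{jk}|\ \mathbb E\,K(k-j+X_k-X_j).\]
With $\lambda=\lambda_i(0)$ we compute
\[\mathbb E\,e^{X_j-X_k}=1+\lambda(1-\lambda)(e+e^{-1}-2)+O(\delta)\ge1+c_0 .\]
The potential thus decreases by at least $c_0\sum_{j<k}e^{-(k-j)}|\omega_{jk}|$. This proves \eqref{area}. \qed

\end{document}
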